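\documentclass[10pt,oneside]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}
\def\m{\mathfrak m}\def\g{\mathfrak g}\def\z{\mathfrak z}\def\rr{\mathfrak r}
\def\G{\mathcal G}\def\D{\mathcal D}\def\sl{\mathfrak{sl}_2}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\CS}{CS}

\begin{document}

\title{Capped gropes and stably non-slice links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a link which bounds gropes of every height in the 4-ball, and whose $k$-fold split union is not topologically slice in any 4-manifold with mod 5 second Betti number less than $k/500$. Nothing is assumed about fundamental groups or about the homology classes of the discs. Consequently the 4-genus is unbounded on the intersection of the grope filtration of links, and no fixed number of stabilisations repairs the failure of disc embedding. The proof uses a Chern--Simons invariant in characteristic five, a weight filtration which bounds the effect of second homology, and Kielak's theorem on RFRS groups.
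\end{abstract}

\maketitle

\section{Introduction}

This paper measures the failure of disc embedding in dimension four, and applies the measurement to the slicing problem for links.

Cha and Powell \cite{CP} derive their results on Casson towers from two facts about a capped grope of height $1.5$. It contains gropes of every height \cite[Lemma~3.7]{CP}, and under a good group hypothesis its boundary is slice \cite[Theorem~3.4]{CP}. Three recent preprints of OpenAI \cite{O1,O2,O3} show that disc embedding fails without such a hypothesis.

Two questions remain. First, the missing discs do exist after connected sum with enough copies of $S^2\times S^2$, and one may ask whether a bounded number always suffices. Second, the obstruction of \cite{O1,O2,O3} needs a map from the 4-manifold to a graph, and the exterior of an arbitrary collection of slice discs need not admit one. We answer the first question and remove the second restriction.

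\subsection{Links which are not stably slice}

All 4-manifolds are compact, oriented and topological. A link in $S^3=\partial W$ is \emph{slice in $W$} if its components bound disjoint locally flat discs in $W$. Write $L_k$ for the split union of $k$ copies of $L$.

\begin{theoremalpha}\label{thm:A}
There is a link $L\subset S^3$ with the following properties.
\begin{enumerate}
\item For every $h$, the components of $L$ bound disjoint framed gropes of height $h$ in $D^4$.
\item If $L_k$ is slice in a 4-manifold $W$ with boundary $S^3$, then $b_2(W;\Z/5)\ge k/500$.
\end{enumerate}
\end{theoremalpha}

By (1), each $L_k$ is $(h)$-solvable for all $h$ \cite[Theorem~8.11]{COT}, and its Milnor invariants vanish. For lower bounds on the number of stabilisations which come from signatures, see \cite{CN}.

\begin{corollaryalpha}\label{cor:B}
If the components of $L_k$ bound disjoint locally flat orientable surfaces in a homology 4-ball, then the sum of their genera is at least $k/1000$. In particular the topological 4-genus is unbounded among links which bound gropes of every height.
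\end{corollaryalpha}

There is an evident linear upper bound, so the order of growth is correct.

\begin{corollaryalpha}\label{cor:C}
For every closed 4-manifold $Q$ there is a properly immersed capped grope of height $1.5$ in a 1-handlebody $H$ whose boundary circles do not bound disjoint locally flat discs in $H\mathbin{\#}Q$.
\end{corollaryalpha}

Our results concern links with many components. They do not decide whether a knot which bounds gropes of every height is slice. They also leave open the two main questions of \cite{CP}, on Casson towers of height three and on homotopy ribbon discs.

\subsection{Our proof and earlier work}

We take the overall plan from \cite{O1,O2}. One imposes triple commutator relations, cuts the 4-manifold along walls with torus boundary, and attaches a Chern--Simons potential to each wall. The two ideal identities in Proposition~\ref{prop:piece}, the correction made there, and the pairing of transverse families in rings truncated by $p$th powers all have counterparts in those papers. We use none of their theorems, and we add three ingredients.

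The first is a potential in a \emph{fixed} characteristic. In \cite{O1,O2} the potentials are constructed over $\mathbb C$ and then specialised to a characteristic $p$ which depends on the hypothetical discs. That would not suffice here, since in our estimate each class in $H_2$ costs a multiple of $p-1$. The Frobenius kernel of $SL_2$ has no third cohomology \cite{FP}, so it carries no Chern--Simons class. We show that a central extension of it does.

The second is a weight filtration, which turns the obstruction into an inequality involving $b_2$ (Theorem~\ref{thm:walls}).

The third produces walls from arbitrary slice discs. After passing to a finite cover, we retract a long segment of an infinite cyclic cover onto a graph. The use of Novikov rings to find free groups in such a segment comes from Kielak and Linton \cite{KL}. The two ends of the segment contribute a bounded error, which the inequality tolerates.

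\subsubsection*{Organisation of the paper}
Section~\ref{sec:def} defines wall systems and constructs $L$. Section~\ref{sec:cs} constructs the Chern--Simons invariant, and Section~\ref{sec:pot} applies it to a wall system. Section~\ref{sec:weights} proves the inequality. Section~\ref{sec:slice} proves Theorem~\ref{thm:A} and the corollaries.

\section{Preliminary definitions}\label{sec:def}

Throughout, $p=5$ and $\F=\Z/p$. Homology and Betti numbers have coefficients in $\F$ unless we say otherwise.

\subsection{Blocks and walls}

A \emph{block} is the exterior of an unlink with at most six components in a connected sum of copies of $S^1\times S^2$. Its boundary tori are its \emph{ports}. Each port has a meridian and a longitude, and the longitudes bound disjoint discs in the block.

Let $K_0$ be the block with six ports in $\#^9S^1\times S^2$. Its fundamental group is free on based meridians $z_1,\dots,z_6$ and nine \emph{extra loops} $\lambda_{ij}$, $1\le i,j\le3$. For $\Sigma\subset\{1,2,3\}^2$, let $c_i$ be the product of the $\lambda_{ij}$ with $(i,j)\in\Sigma$, in order of $j$. The \emph{test words} are
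\begin{equation}\label{eq:test}
[c_1z_ac_1^{-1},[c_2z_bc_2^{-1},c_3z_cc_3^{-1}]],
\end{equation}
for all $a<b<c$ and all $\Sigma$.

\begin{definition}
A \emph{wall system} in a 4-manifold $X$ is a finite collection of disjoint, connected, two-sided, properly embedded 3-manifolds, the \emph{walls}, each of which is closed or has a torus as its boundary. The components of $X$ cut along the walls are the \emph{pieces}. We require that each piece meets $\partial X$ in a block or not at all, and that on each torus the meridian from one side is the longitude from the other.

A set of blocks is \emph{tested} if each is identified with $K_0$, its test words are trivial in the fundamental group of its piece, and the extra loops of all these blocks are linearly independent in $H_1(X)$.
\end{definition}

\begin{theorem}\label{thm:walls}
Suppose a wall system in $X$ has $m$ blocks, and there is a tested set containing all but $\delta$ of them. Then $m\le4\delta+488\,b_2(X)$.
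\end{theorem}

\subsection{The link}

Glue the ports of $K_0$ in three pairs, exchanging meridians and longitudes, to obtain a closed oriented 3-manifold $N$. Since $K_0$ is a connected sum of six solid tori and nine copies of $S^1\times S^2$, we have $N\cong\#^{12}S^1\times S^2$. The $z_a$ are trivial in $\pi_1N$. This group is free on the extra loops and three \emph{crossing loops}, each of which passes once through one of the tori. Identify $N$ with zero surgery on a 12-component unlink $U$. Then $N$ bounds the exterior $H$ of the standard discs for $U$ in $D^4$.

The next construction follows \cite[Lemma~2.3]{O2}. Attach one punctured torus to another along a curve of a symplectic basis. The result is a grope of height $1.5$ with three tips $a,x,y$. Its neighbourhood in $\mathbb R^3$ is a handlebody with one handle for each tip, and its boundary represents $[a,[x,y]]$. For each test word embed a copy of this handlebody in $K_0$, so that the tips represent the three conjugates in \eqref{eq:test}. Make the copies disjoint.

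The tips are null-homotopic in $H$. After giving some of the handles a full twist, and adding local kinks to the null-homotopies, the tips bound framed immersed discs in $H$. Push the gropes slightly into $H$, keeping their boundaries in $N$ and the discs deeper inside. This gives a properly immersed capped grope of height $1.5$ in $H$.

Let $R\subset K_0$ be its boundary, which represents the test words. Regard $R$ as a link in the complement of $U$, and put $L=U\cup R$. By \cite[Lemma~3.7]{CP}, $R$ bounds disjoint framed gropes of every height in $H$. This proves Theorem~\ref{thm:A}(1).

\section{A Chern--Simons invariant in characteristic five}\label{sec:cs}

A \emph{test ring} is a finite commutative local $\F$-algebra with residue field $\F$, in which every element of the maximal ideal $\m$ has zero $p$th power. It is \emph{free} if it has the form $\F[w_1,\dots,w_n]/(w_1^p,\dots,w_n^p)$. A homomorphism from a free ring to a test ring is given by arbitrary images of the $w_i$ in $\m$, so it lifts along surjections.

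\begin{lemma}\label{lem:exp}
Let $A=\F[w_1,\dots,w_n]/(w_i^{n_i})$ with all $n_i\le p$. There is a homomorphism $E$ from the additive group $\m^2$ to $A[\tau]^\times$ such that
\[
E(fg)=\sum_{i<p}(\tau fg)^i/i!\qquad(f,g\in\m).
\]
It commutes with all homomorphisms between such rings.
\end{lemma}

\begin{proof}
Lift to $\Z_{(p)}[w]/(w_i^{n_i})$. For $f$ without constant term, $\exp(\tau f)$ has coefficients in this ring, because that is so for multiples of monomials. Its reduction $E(f)$ depends only on $f$ modulo $p$. For $i\ge p$ we have $(fg)^i/i!=g^i\cdot f^i/i!\equiv0$ modulo $p$, which gives the formula. The formula determines $E$ on $\m^2$, so $E$ is natural.
\end{proof}

Let $G_1$ be the Frobenius kernel of $SL_2$. Its points in a test ring are the matrices in $SL_2$ congruent to the identity modulo $\m$, and its coordinate ring is free on three generators.

Suppose $\G$ is a group scheme with free coordinate ring and Lie algebra $\g$. Let $P_n$ be the ring of functions of elements $g_{ij}\in\G$, $0\le i<j\le n$, one for each edge of an $n$-simplex. The alternating sum of the face maps is a differential $\delta\colon P_n\to P_{n+1}$. Let $F_{ijk}\in\g\otimes P_n$ be the vector of coordinates of $g_{ij}g_{jk}g_{ik}^{-1}$. Let $J\subset P_n$ be the ideal generated by the components of all the $F_{ijk}$.

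\begin{proposition}\label{prop:s}
There are a central extension $\G$ of $G_1$ with free coordinate ring and $\dim\g\le6$, a bilinear form $\Theta$ on $\g$, and an element $s\in\m^2\subset P_3$, such that
\[
\delta s\equiv\Theta(F_{012},F_{234})\pmod{\m J^2}.
\]
The form $B=\Theta+\Theta^T$ is nondegenerate on $\g$ and on $\z=\ker(\g\to\sl)$.
\end{proposition}

\begin{proof}
\emph{The extension.} Consider the normalised double complex of $j$-forms on $G_1^n$, with the differential $\delta$ of the nerve, the exterior derivative $d$, and the cup product.

For a free ring, the cohomology of $d$ is the exterior algebra on $H^1$. The map $f\mapsto f^{p-1}df$ induces a natural isomorphism $\m/\m^2\cong H^1$; this is Cartier's isomorphism, and it is checked one variable at a time. So the $j$th cohomology of $d$ on the nerve is $\Lambda^jV_\bullet$, where $V_n=(\sl^*)^n$. The cosimplicial module $V_\bullet$ has cohomology $\sl^*$, in degree one only. For $j<p$, the module $\Lambda^jV_\bullet$ is a summand of $V_\bullet^{\otimes j}$. Its cohomology therefore lies in degree $j$ and is spanned by products. It follows that the total complex has $H^2\cong\sl^*$, and that its $H^4$ is spanned by products of classes in $H^2$.

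The form $\tr(g^{-1}dg\wedge dh\,h^{-1})$ on $G_1^2$ and the form $\pm\frac13\tr(g^{-1}dg)^3$ on $G_1$ make up a cocycle $c$ of total degree four; see \cite{Wei}. Diagonalising a quadratic form, we find that $c$ is cohomologous to $\sum_{a=1}^rc_a\,\theta_a\cup\theta_a$, where $r\le3$, the $c_a\in\F$ are nonzero, and the $\theta_a$ are cocycles of total degree two.

Each $\theta_a$ consists of a function $W_a$ on $G_1^2$, with $\delta W_a=0$, and a 1-form on $G_1$. Let $\G$ have coordinates $(g,y_1,\dots,y_r)$, with $y_a^p=0$, and multiplication
\[
(g,y)(g',y')=(gg',\,y+y'+W(g,g')).
\]
On $\G$ we have $W_a=-\delta y_a$. Hence $\theta_a$ is cohomologous to a cocycle $\omega_a$ consisting of a single 1-form on $\G$, which restricts to $\pm dy_a$ on $\z$. So $\tilde c=c-\sum c_a\,\omega_a\cup\omega_a$ is exact on the nerve of $\G$. It has no components of form degree zero or one. At the identity its 2-form component is $B_0(dX_1,dX_2)$, where $X_1,X_2$ are coordinates on the two factors and
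\[
B_0(X,X')=\tr(XX')\pm\sum c_a\,\omega_a(X)\omega_a(X').
\]
This form is symmetric, and nondegenerate on $\g$ and on $\z$.

Choose a primitive of $\tilde c$, with components $\gamma^j$ which are $j$-forms on $\G^{3-j}$. Adjusting signs, we have $\delta\gamma^0=0$ and $d\gamma^0=\delta\gamma^1$, and the 2-form component of $\tilde c$ is $\pm d\gamma^1\pm\delta\gamma^2$. By normalisation $\gamma^0\in\m^3$, and the lowest terms of $\gamma^1$ are $a(X_1,dX_2)+a'(dX_1,X_2)$ for bilinear forms $a,a'$. At the identity, $\delta\gamma^2$ is given by an alternating form in $dX_1,dX_2$. Thus $\Theta=a'-a$ has symmetric part $\pm B_0$.

\emph{The cochain.} Let $r$ now denote the map which sends $(g_{ij})$ to $(g_{01},g_{12},\dots)$ in the nerve. It commutes with the face maps $d_i$ modulo $J$. For a 1-form $\eta$ and points $P\equiv P'$ modulo $J$, write $\eta(P;P')$ for the value of $\eta$ at $P$ on the coordinate difference $P'-P$. Modulo $J^2$ this is natural, and $\eta(P;P')+\eta(P';P'')\equiv\eta(P;P'')$. Put
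\[
K\eta=\sum_i(-1)^i\,\eta(d_ir;\,rd_i).
\]
Modulo $J^2$, Taylor's formula gives $\delta r^*f-r^*\delta f\equiv K(df)$ for functions $f$. The simplicial identities give
\[
\delta K\eta+K\delta\eta\equiv\sum_{i,j}(-1)^{i+j}\eta(d_id_jr;\,rd_id_j)=0.
\]
So $s=r^*\gamma^0+K\gamma^1$ satisfies $\delta s\in J^2$.

Let $A$ be the $\g$-valued cochain of coordinates of the $g_{ij}$. The quadratic part of $s$ is $a'(\delta A\cup A)-a(A\cup\delta A)$, so that of $\delta s$ is $\Theta(\delta A\cup\delta A)$. The linear part of $F$ is $\delta A$. Finally $J^2\cap\m^3=\m J^2$, because $J$ is generated by part of a coordinate system.
\end{proof}

Fix these data. Let $A$ be a test ring, $I\subset\m$ an ideal, $X$ a connected space, and $\rho\colon\pi_1X\to\G(A/I)$ a homomorphism. Represent $\rho$ by a cocycle on the singular 1-simplices, and lift its values arbitrarily to $\G(A)$. Then $F$ takes values in $I$, and $\delta s$ takes values in $I^2$. Evaluating $s$ on cycles defines
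\[
\CS(\rho,\zeta)\in A/I^2\qquad(\zeta\in H_3(X)).
\]
Two choices extend to a choice on $X\times[0,1]$, so $\CS$ is well defined. It is additive in $\zeta$, and natural in $X$ and in $(A,I)$. Likewise $F$ defines a natural class
\[
o(\rho)\in H^2(X)\otimes\g\otimes I/\m I,
\]
which is the obstruction to lifting $\rho$ to $\G(A/\m I)$.

Suppose $\pi_1X$ is finitely generated. Then the homomorphisms $\pi_1X\to\G$ are represented by a test ring. A \emph{chart} of $X$ is a presentation of this ring as $O/J$, with $O$ free and $J\subset\m^2$. Its tangent space is $H^1(X)\otimes\g$. If $X$ is a closed oriented 3-manifold, a \emph{potential} is a lift $S\in O$ of $\CS(\rho,[X])\in O/J^2$, where $\rho$ is the universal homomorphism.

\begin{lemma}\label{lem:grad}
Let $(O,J)$ be a chart of $X$, and $o=o(\rho)$.
\begin{enumerate}
\item The components of $o$ span $J/\m J$.
\item Suppose $X$ is a closed oriented 3-manifold with potential $S$. Let $\partial$ be a coordinate derivation, with tangent vector $e\in H^1(X)\otimes\g$. Then
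\[
\partial S\equiv\pm B(o\cup e)[X]\pmod{\m J},
\]
with a universal sign. In particular $\partial S\in J$ and $S\in\m^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose a nonzero functional on $J/\m J$ kills $o$, and let $J'\subset J$ be its kernel. Then $\rho$ lifts to $O/J'$, so $O/J'\to O/J$ has a section. As $J\subset\m^2$, the section is onto. This contradicts $J'\ne J$.

(2) Let $g$ be a lifted cochain, and work over $O[\epsilon]/(\epsilon^2)$. On $X\times[0,1]$ use $g+\epsilon\partial g$ for the edges lying in $X\times1$, and the pullback of $g$ for all other edges. Evaluating $\delta s$ on the product chain gives $\pm\epsilon\,\partial(s(g)[X])$.

Write $F=F^0+\epsilon F^1$. Then $F^0$ has values in $J$ and represents the pullback of $o$. Modulo $\m$, the cochain $F^1$ is a relative cocycle, representing the product of $\pm e$ with the generator of $H^1([0,1],\partial)$. By Proposition~\ref{prop:s}, the coefficient of $\epsilon$ in $\delta s$ is $\Theta(F^0\cup F^1)+\Theta(F^1\cup F^0)$ modulo $\m J$. This gives the formula for $S=s(g)[X]$. It holds for every potential, since $\partial(J^2)\subset\m J$.
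\end{proof}

\section{Potentials of a wall system}\label{sec:pot}

Fix a wall system as in Theorem~\ref{thm:walls}, and put $b=b_2(X)$.

\subsection{Walls}

For a closed wall choose a chart $(O,J)$ and a potential $S$.

Suppose that a wall $Y$ has torus boundary. The image of $H_1(\partial Y)$ in $H_1(Y)$ has dimension one. Name the two distinguished curves $\alpha,\beta$ so that $\alpha\ne0$ in $H_1(Y)$. The side on which $\alpha$ is the meridian is \emph{positive}, and the other side is \emph{negative}. Let $Y^+$ and $Y^-$ be the Dehn fillings which kill $\beta$ and $\alpha$ respectively. Thus each side kills its own longitude.

Choose a chart $(O,J)$ and a potential $S$ for $Y^-$. Write $h=(h_i)$ for the generators of $O$. Lift the image in $G_1(O/J)$ of the holonomy of $\beta$ to a matrix in $G_1(O)$. Let $I$ be the ideal generated by the entries of this matrix minus the identity.

\begin{lemma}\label{lem:wall}
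There are a chart $(O^+,J^+)$ and a potential $S^+$ for $Y^+$, and a vector $x\in\g\otimes O^+$, with the following properties.
\begin{enumerate}
\item If $\beta=0$ in $H_1(Y)$ then $O^+=O[x]/(x^p)$, and otherwise $O^+=O$. The linear part of $x$ is evaluation on $\alpha$. On classes which vanish on $\partial Y$, the linear parts of $h$ in the two charts agree.
\item $S^+-S\in(x)\m$.
\item If $\beta=0$ in $H_1(Y)$, there is $\xi\in\g$ with nonzero image $\bar\xi\in\sl$ as follows. The substitution $x=t\xi$, with $t^2=0$, takes the $G_1$-holonomy of $\alpha$ to $1+t\bar\xi$. It takes $S^+$ to $S+tq$, where $q\in J+I$.
\end{enumerate}
\end{lemma}

\begin{proof}
The homomorphisms which kill both $\alpha$ and $\beta$ are represented by a quotient $O/J_0$. Here $J_0\subset\m^2$, because $\beta$ is a multiple of $\alpha$ in $H_1(Y)$. This ring is also a quotient of the representing ring for $Y^+$. Lift the $h_i$ to the latter, and let $x$ lift the coordinates of the holonomy of $\alpha$. We use coordinates on $\G$ which include three coordinates pulled back from $G_1$. This gives (1), with $J^++(x)=J_0O^++(x)$.

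Both fillings map to $Y/\partial Y$ with degree one, and over $O/J_0$ both holonomies come from that space. By naturality, $S^+\equiv S$ modulo $J_0^2$, after setting $x=0$ when $x$ consists of coordinates. Hence $S^+-S\in(J^+)^2+(x)\m$. Change $S^+$ by an element of $(J^+)^2$ to obtain (2).

For (3), let $q_v\in J_0$ be the derivative of $S^+$ at $x=0$ in the direction $v\in\g$ of the $x$ variables. Over $O/J$ there is a homomorphism from $\pi_1Y$, and its holonomy on $\beta$ is trivial modulo $J_0$. So modulo $J+\m J_0$, the obstruction class of $Y^+$ is $\pm\bar\beta$ times the Poincar\'e dual of the core of the filling, where $\bar\beta$ is the coordinate vector of that holonomy. The core is homologous to $\alpha$. Lemma~\ref{lem:grad} gives
\[
q_v\equiv\pm B(\bar\beta,v)\pmod{J+\m J_0}.
\]
Let $v_a$ be a basis of $\z$. By Nakayama's lemma, $J_0=J+I+(q_{v_a})$. Choose a nonzero $\xi\in\z^\perp$. Then $q_\xi\in J+I+\m J_0$, so $q=q_\xi-\sum c_aq_{v_a}$ lies in $J+I$ for some $c_a\in\m\subset O$.

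Replace $x$ by $x+\ell(x)\sum c_av_a$, where $\ell$ is a linear functional with $\ell(\xi)=1$ and $\ell(\z)=0$. This does not change the ideal $(x)$, the linear part of $x$, or its $G_1$ coordinates. The derivative in the direction $\xi$ is now $q$.
\end{proof}

\subsection{Pieces}

The Mayer--Vietoris map
\[
\Lambda\colon\bigoplus_VH^1(V)\longrightarrow\bigoplus_YH^1(Y)
\]
has cokernel of dimension at most $b$. For a wall $Y$ with boundary, let $x_Y$ be the functional on the source which evaluates on $\alpha$ in the piece on the positive side. Since $\alpha$ bounds on the negative side, $x_Y$ is $\Lambda$ followed by evaluation on $\alpha$, up to sign. Hence the $x_Y$ satisfy at most $b$ independent linear relations.

Choose a set of walls for which the $x_Y$ form a basis of their span, and call these walls \emph{active}. At most $b$ walls with boundary are inactive. On an active wall $\beta=0$ in $H_1(Y)$: otherwise $\alpha$ would be a multiple of $\beta$, which bounds on the positive side, and $x_Y$ would vanish.

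Restrictions of classes in $H^1(X)$ lie in the kernel of $\Lambda$, and take arbitrary values on the extra loops of the tested blocks. Two facts follow.
\begin{itemize}
\item[(a)] The active $x_Y$ and the evaluations on these extra loops are jointly independent.
\item[(b)] The map $\Lambda$ takes their common kernel to a subspace of codimension at most $b$ in $\bigoplus_Y\ker(H^1(Y)\to H^1(\partial Y))$.
\end{itemize}

Each wall has two \emph{sides} $\sigma$, and each side belongs to a piece. On the positive side of an active wall put
\[
O_\sigma=O[t_\sigma]/(t_\sigma^2),\qquad S_\sigma=\pm(S+t_\sigma q),\qquad\mu_\sigma=t_\sigma.
\]
On every other side put $O_\sigma=O$ and $S_\sigma=\pm S$. On the negative side of an active wall put $\mu_\sigma=q$. The signs are given by the boundary orientation, so they are opposite on the two sides of a wall. For a piece $V$, let
\[
O_V=\bigotimes_{\sigma\in V}O_\sigma,\qquad S_V=\sum_{\sigma\in V}S_\sigma.
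\]

Given a homomorphism $\rho\colon O_V\to A$, call $P\in O_V$ \emph{removable} if there is a homomorphism $\rho'\colon O_V\to A[\eta_0,\dots,\eta_9]/(\eta_i^2)$, equal to $\rho$ modulo the $\eta_i$, with
\[
\rho'(S_V)=\eta_0\cdots\eta_9\,\rho(P).
\]

\begin{proposition}\label{prop:piece}
For each piece $V$ there are a free ring $A_V$, an integer $d_V\ge0$, and a homomorphism $\rho_V\colon O_V\to A_V[t_\sigma]/(t_\sigma^2)$ which fixes the $t_\sigma$, with the following properties.
\begin{enumerate}
\item $\rho_V(S_V)$ is a sum of $d_V$ products of two elements of $\m$, and $\sum_Vd_V\le24b$.
\item Set all $t_\sigma=0$. For each wall and each generator $h_i$ of its ring $O$, take the difference of the images of $h_i$ from the two sides. These differences form a coordinate system of $\bigotimes_VA_V$.
\item Suppose $V$ contains a tested block whose six ports lie on active walls, and $d_V=0$. For any three of these six sides, $\mu_{\sigma_1}\mu_{\sigma_2}\mu_{\sigma_3}$ lies in the ideal generated by the removable elements.
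\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Closing up the walls.} Filling the longitudes of a block $K$ gives the boundary of a 1-handlebody with the same fundamental group as $K$. If $V$ contains a block, glue this handlebody to $V$ along it. We obtain a manifold $\hat V$ with $\pi_1\hat V=\pi_1V$, whose boundary consists of closed walls and fillings $Y^\pm$.

The map $H_2(V)\to H_2(\hat V)$ is onto. So the rank $\kappa_V$ of the intersection form of $\hat V$ equals that of $V$, and $\sum\kappa_V\le b$. By duality, $\kappa_V$ is the dimension of the kernel of $H^2(\hat V)\to H^2(\partial\hat V)$.

Let $(A,\rr)$ be a chart of $\hat V$. Restrict its universal homomorphism to the boundary components, using the whiskers of the meridians, and lift. This gives a homomorphism $\rho$ to $A$ from the tensor product of their charts. Let $\Psi$ be the signed sum of their potentials. The boundary is null-homologous in $\hat V$, so
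\[
\rho(\Psi)\in\rr^2.
\]

\emph{The gradient ideal.} Let $v$ be the vector of elements $\rho(\partial\Psi/\partial h_i)$, taken over all boundary components. We do not differentiate in the $x$ variables. By Lemma~\ref{lem:grad}, the entries of $v$ lie in $\rr$. Modulo $\m\rr$, they are the pairings of the obstruction class of $\hat V$ with the corresponding classes in $H^1(\partial\hat V)\otimes\g$.

Classes restricted from $\hat V$ pair to zero with this obstruction class, and by (a) they account for the $x$ directions of the active walls. Let $i_V$ be the number of positive sides of inactive walls in $V$. Poincar\'e duality on $\partial\hat V$, Lemma~\ref{lem:grad}(1) and Nakayama's lemma give
\begin{equation}\label{eq:ideal}
\rr=(v)+(f_1,\dots,f_d),\qquad d\le6(\kappa_V+i_V).
\end{equation}

\emph{The correction.} Write $\rho(\Psi)=v^TMv+\sum f_jf_j'$, with $f_j'\in\rr$. Replacing $\rho(h)$ by $\rho(h)+Cv$ changes the first term to
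\[
v^T(M+C+C^T\Gamma C)v.
\]
The matrix $\Gamma$ depends on $C$, and has entries in $\m$ because $\Psi\in\m^3$. So the equation $C=-M-C^T\Gamma C$ can be solved by iteration. After this change, $\rho(\Psi)=\sum f_jf_j'$. The map $\rho$ is unchanged modulo $\rr$, and the ideal $(v)$ is unchanged by Nakayama's lemma.

By Lemma~\ref{lem:wall}(2), we may replace $S^+$ by $S$ on the inactive walls at the cost of $6i_V$ further products.

\emph{Specialisation.} By (a), we can choose coordinates on $A$ which include $\rho(x)$ for the positive sides of active walls. If the block of $V$ is tested, we also include lifts of the coordinates of the holonomies of its extra loops. Substitute $t_\sigma\xi$ for the former and zero for the latter.

On the span of the remaining coordinate directions, over all pieces, the linear part of the differences in (2) is $\Lambda\otimes\g$. By (b), its cokernel has dimension at most $6b$. Set some of the remaining coordinates to zero, so that this map becomes injective and keeps its image.

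Next choose at most $6b$ generators $h_i$ whose directions span a complement of the image. For each, adjoin a new variable $w$ with $w^p=0$ to an adjacent piece, and add $w$ to $\rho(h_i)$ on that side. This changes $\rho(S_V)$ by an element of $w\m$.

Now (2) holds. Let $d_V$ be $6(\kappa_V+2i_V)$ plus the number of variables adjoined to $V$. Then (1) holds as well.

\emph{The test words.} Let $V$ be as in (3), so that $\rr=(v)$ and $\rho(\Psi)=0$. Let $e,f$ be the standard nilpotent generators of $\sl$, and choose $X_{ij}\in\{e,f\}$. Repeat the specialisation, but now give $\lambda_{ij}$ a holonomy lifting $1+u_{ij}X_{ij}$, where $u_{ij}^2=0$. Call the resulting homomorphism $\rho_u$, and let $u$ be the product of the nine $u_{ij}$.

Suppose $u\rho_u(P)$ lies in the image of $\rr$, say $u\rho_u(P)=\sum c_iv_i$. Adding $\eta_0c_i$ to $\rho_u(h_i)$, where $\eta_0^2=0$, shows that $P$ is removable. In particular, for a negative side every element of $J$ is removable.

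Let $Z_\sigma\in G_1(O_\sigma)$ be the lifted holonomy of the meridian on the side $\sigma$. Let $I_\sigma$ be the ideal generated by the entries of $Z_\sigma-1$. By Lemma~\ref{lem:wall}(3), $\mu_\sigma\in I_\sigma$ on a positive side, and $\mu_\sigma\in J+I_\sigma$ on a negative side. It therefore suffices to show that the removable elements generate an ideal containing $\mathcal I=I_{\sigma_1}I_{\sigma_2}I_{\sigma_3}$.

For $\Sigma\subset\{1,2,3\}^2$, let $T_\Sigma$ be the value of the test word \eqref{eq:test} on the three matrices $Z_{\sigma_i}$ and the $1+u_{ij}X_{ij}$. The entries of $T_\Sigma-1$ map into the image of $\rr$, since the block is tested. For $\Sigma'\subset\Sigma$, we obtain $T_{\Sigma'}$ from $T_\Sigma$ by setting some $u_{ij}$ to zero. Hence
\[
\sum_{\Sigma'\subset\Sigma}(-1)^{|\Sigma|-|\Sigma'|}(T_{\Sigma'}-1)=P_\Sigma\prod_{(i,j)\in\Sigma}u_{ij}
\]
for a matrix $P_\Sigma$ over $O_V$, whose entries are removable. The test word is trivial when any one of the $Z_{\sigma_i}$ is trivial, so these entries lie in $\mathcal I$. Modulo $\m\mathcal I$,
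\[
P_\Sigma\equiv[D_1\bar Z_1,[D_2\bar Z_2,D_3\bar Z_3]],\qquad D_i=\prod_{(i,j)\in\Sigma}\ad X_{ij},
\]
where $\bar Z_i$ is the traceless part of $Z_{\sigma_i}$.

Writing $e,f$ also for their adjoint actions, the nine operators
\[
1,\ ef,\ fe,\ e,\ fe^2,\ f,\ ef^2,\ e^2,\ f^2
\]
form a basis of $\operatorname{End}(\sl)$. The three $D_i$ can be chosen independently from this list, and the triple bracket of $\sl$ is nonzero. So the entries of the $P_\Sigma$, over all choices, span $\mathcal I/\m\mathcal I$. Nakayama's lemma completes the proof.
\end{proof}

\section{Weights}\label{sec:weights}

Let $\mathcal O=\F[[\tau^{-1}]]$. Consider a ring $O$ as in Lemma~\ref{lem:exp} and an element $S\in\m^2$. For $w\in\Z$, define $\mathcal F_w(O,S)\subset O$ to be the reduction modulo $\tau^{-1}$ of
\[
\{g\in O\otimes\mathcal O : E(S)g\in\tau^w\,O\otimes\mathcal O\}.
\]
This is an increasing filtration by ideals. For a side $\sigma$ we use the filtration of $(O_\sigma,S_\sigma)$. On a side of an active wall, an element is \emph{marked in weight $w$} if it lies in $\mu_\sigma\mathcal F_w+\mathcal F_{w-1}$.

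For a free ring let $\int$ denote the coefficient of the product of the $(p-1)$st powers of the generators. The pairing $\int fg$ is perfect.

\begin{lemma}\label{lem:edge}
For each wall there are dual bases $g_i,g_i^*$ of $O$ and integers $w_i$ as follows. Put $\gamma_i=t_\sigma g_i$ if the wall is active, and $\gamma_i=g_i$ otherwise. Then $\gamma_i\in\mathcal F_{w_i}$ on one side, the positive side if the wall has boundary, and $g_i^*\in\mathcal F_{-w_i}$ on the other. If the wall is active then, for each $i$, at least one of $\gamma_i$ and $g_i^*$ is marked in its weight.
\end{lemma}

\begin{proof}
Absorb the orientation sign into $S$ and $q$. By the theory of elementary divisors, $O\otimes\mathcal O$ has a basis $e_i$ such that the $\tau^{-w_i}E(S)e_i$ form another basis, for some integers $w_i$. Then $\mathcal F_w(O,S)$ is spanned by the reductions of the $e_i$ with $w_i\le w$. Multiplication by $E(S)$ is self-adjoint, with inverse $E(-S)$. So the dual basis has the same property for $-S$, with integers $-w_i$. Hence
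\[
\mathcal F_w(O,S)^\perp=\mathcal F_{-w-1}(O,-S).
\]
For a wall which is not active, any basis adapted to the filtration will do.

For an active wall, multiplication by $q$ acts on each graded quotient. Choose a basis $g_i$ adapted to the filtration and to the kernels of these actions. Clearly $t_\sigma g_i\in\mathcal F_{w_i}(O_\sigma,S_\sigma)$.

If $g_i$ is not one of the basis vectors in the kernel, then $g_i^*$ annihilates the kernel. Its class in the dual graded quotient therefore lies in the image of $q$, and $g_i^*$ is marked.

Otherwise $qg_i\in\mathcal F_{w-1}(O,S)$, where $w=w_i$. Choose lifts $g$ of $g_i$ and $g_2$ of $qg_i$ which exhibit the weights $w$ and $w-1$. Write $qg-g_2=\tau^{-1}g_1$ with $g_1\in O\otimes\mathcal O$. With $t=t_\sigma$,
\[
E(S+tq)(g-tg_1)=E(S)g+t\tau E(S)g_2\in\tau^w\,O_\sigma\otimes\mathcal O.
\]
So the reduction of $g-tg_1$ lies in $\mathcal F_w(O_\sigma,S_\sigma)$. Its product with $t$ is $\gamma_i$, which is therefore marked.
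\end{proof}

Define a functional $\Phi_V$ on $O_V$ by applying $\rho_V$, taking the coefficient of the product of all the $t_\sigma$, and then applying $\int$. Call $V$ \emph{regular} if it satisfies the hypotheses of Proposition~\ref{prop:piece}(3).

\begin{lemma}\label{lem:vertex}
Let $\gamma_\sigma\in\mathcal F_{w_\sigma}$ for the sides $\sigma$ of $V$, and put $w=\sum w_\sigma$. Suppose $\Phi_V(\bigotimes\gamma_\sigma)\ne0$. Then $w\ge-(p-1)d_V$. If $V$ is regular and three of the $\gamma_\sigma$ are marked in their weights, then $w\ge1$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the product of lifts which exhibit the weights, so that $E(S_V)\gamma=O(\tau^w)$. By Lemma~\ref{lem:exp},
\[
\rho_V(\gamma)=E(-\rho_V(S_V))\,\rho_V(E(S_V)\gamma).
\]
The first factor on the right has degree at most $(p-1)d_V$ in $\tau$. If $w<-(p-1)d_V$, then $\Phi_V(\gamma)$ vanishes modulo $\tau^{-1}$. This proves the first assertion.

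Now suppose $V$ is regular and $w\le0$. Let $P$ be removable, by way of $\rho'$. Define $\Phi'$ like $\Phi_V$, but using $\rho'$ and also taking the coefficient of $\eta_0\cdots\eta_9$. Since $\rho'(E(S_V))=1+\tau\eta_0\cdots\eta_9\rho_V(P)$, we have
\[
\tau\,\Phi_V(P\gamma)=\Phi'(E(S_V)\gamma)-\Phi'(\gamma)\in\mathcal O.
\]
So $\Phi_V$ vanishes on $P\cdot\bigotimes\mathcal F_{w_\sigma}$. As $\bigotimes\mathcal F_{w_\sigma}$ is an ideal, the same holds for all $P$ in the ideal generated by the removable elements. In particular it holds for $P=\mu_{\sigma_1}\mu_{\sigma_2}\mu_{\sigma_3}$.

Expand the three marked factors. The term containing all three $\mu_{\sigma_i}$ is killed by $\Phi_V$, as we have just seen. Every other term has total weight at most $-1$, and is killed by the first assertion. This contradicts $\Phi_V(\bigotimes\gamma_\sigma)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walls}]
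For dual bases of $O$, the tensor $\sum g_i\otimes g_i^*$ does not depend on the basis. Using monomials, we see that it equals $\prod_j(h_j\otimes1-1\otimes h_j)^{p-1}$.

Place $\sum\gamma_i\otimes g_i^*$ on each wall, and apply $\bigotimes_V\Phi_V$. The factors $t_\sigma$ in the $\gamma_i$ have the effect of setting $t_\sigma=0$ in $\rho_V$. The result is thus $\int$ of the product of the $(p-1)$st powers of the coordinates in Proposition~\ref{prop:piece}(2). This product spans the socle, so the result is nonzero.

Hence we can choose one index $i$ on each wall so that every $\Phi_V$ is nonzero on the chosen elements. The weights on the two sides of a wall cancel. Let $n$ be the number of regular pieces with at least three marked sides. Summing Lemma~\ref{lem:vertex} over the pieces gives
\[
n\le(p-1)\sum d_V\le96b.
\]

Let $m_1$ be the number of regular pieces, and put $m_2=m-m_1$. Then $m_2\le\delta+2b+24b$. At least $3m_1-3m_2$ active walls have regular pieces on both sides, and each has a marked side. On the other hand, the regular pieces have at most $2m_1+4n$ marked sides. Therefore $m_1\le3m_2+4n$, and
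\[
m\le4m_2+4n\le4\delta+488b.\qedhere
\]
\end{proof}

\section{From slice discs to walls}\label{sec:slice}

\subsection{Results on groups}

A group $G$ is \emph{RFRS} if it has a chain $G=G_0\ge G_1\ge\cdots$ of normal subgroups of finite index, with trivial intersection, such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i;\Q)$. Such a group is torsion-free. Its Linnell ring $\D(G)\supset\Q G$ is a division ring, and dimensions over $\D(G)$ are $L^2$-Betti numbers \cite{Kie}. For $\varphi\colon G\to\Z$, the \emph{Novikov ring} consists of the formal rational combinations of group elements whose support meets each set $\{\varphi\le c\}$ in a finite set.

\begin{theorem}[Kielak {\cite[Theorem~4.13 and the proof of Theorem~5.2]{Kie}}]\label{thm:kielak}
Let $G$ be finitely generated and RFRS, with chain $(G_i)$, and infinite. Given a matrix over $\D(G)$, there are a term $G'$ of the chain and an epimorphism $\varphi\colon G'\to\Z$ as follows. Restrict scalars to obtain a matrix over $\D(G')$. Its entries lie in a subring which contains $\Q G'$ and admits a homomorphism, equal to the identity on $\Q G'$, to the Novikov ring of $(G',\varphi)$.
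\end{theorem}

See also the proof of \cite[Proposition~3.2]{Fis}. We use L\"uck's approximation theorem \cite{Lue} as well: for a finite complex or pair with a $G$-cover, each $L^2$-Betti number is the limit of the rational Betti numbers of the covers given by the $G_i$, divided by their degrees.

\begin{lemma}\label{lem:retract}
Let $P$ be a finitely generated torsion-free group. Suppose there are elements $e_1,\dots,e_n\in P$ and derivations $D_j\colon P\to\Q P$ with $D_j(e_i)=\delta_{ij}$. Then the $e_i$ freely generate a free factor of $P$.
\end{lemma}

\begin{proof}
Let $F$ be the subgroup they generate. The Fox derivatives of any relation among the $e_i$ vanish in $\Q F$. So the group of relations is a perfect subgroup of a free group, and is trivial.

The map $g-1\mapsto\sum D_j(g)(e_j-1)$ projects the augmentation ideal of $\Q P$ onto the left ideal generated by the augmentation ideal of $\Q F$. A subgroup of a finitely generated torsion-free group for which this left ideal is a direct summand is a free factor \cite[Section~IV.6]{DD}.
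\end{proof}

\begin{lemma}\label{lem:fill}
For each closed oriented 3-manifold $Z$ there is a constant $C$ such that every map from $Z$ to a finite graph extends over some 4-manifold with boundary $Z$ and $b_2\le C$.
\end{lemma}

\begin{proof}
We may assume that $Z$ is connected. We use two facts from \cite{KM,Sel}. There are finitely many limit group quotients of $\pi_1Z$ such that every homomorphism to a free group factors through one of them. Every limit group $P$ is built from free, free abelian and surface groups by finitely many amalgamations and HNN extensions over cyclic or trivial subgroups.

By the Mayer--Vietoris sequence, $\Omega_3(BP)=H_3(P;\Z)$ is generated by 3-tori. For each of the finitely many quotients, fix a bordism over $BP$ from $Z$ to a union of 3-tori. A homomorphism from $\Z^3$ to a free group has cyclic image, so it extends over some filling $T^2\times D^2$. These fillings give the required 4-manifolds.
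\end{proof}

\subsection{Proof of Theorem \ref{thm:A}(2)}

Suppose $L_k$ is slice in a connected manifold $W$, and put $b=b_2(W)$. We assume $k>500b$ and derive a contradiction.

\subsubsection*{Step 1. The exterior}

The discs bounded by the copies of $U$ represent pairwise orthogonal classes. So at most $b$ of them have nonzero self-intersection. Discard the copies of $L$ which contain these.

Let $X_1$ be the exterior of the discs bounded by the remaining copies of $U$. Its boundary is a connected sum of copies of $N$, and the copies of $R$ bound disjoint discs in $X_1$. Attach 3-handles to make the boundary a disjoint union of copies of $N$.

Let $\Gamma_1$ be a wedge of circles mapping to all the crossing loops and extra loops. Before the 3-handles are attached we have an exact sequence
\[
0\to H_2(X_1)\to H_2(W)\to H_1(\Gamma_1)\to H_1(X_1).
\]
Attaching 3- and 4-handles does not increase $H_2$. So $\dim H_2(X_1,\Gamma_1)\le b$. The group algebra of a finite $p$-group is filtered by trivial modules. Consequently, for any tower of regular $p$-group covers of total degree $d$,
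\begin{equation}\label{eq:cover}
\dim H_2(\tilde X_1,\tilde\Gamma_1)\le db.
\end{equation}

\subsubsection*{Step 2. Derivations}

Let $\pi$ be the quotient of $\pi_1X_1$ by the extra loops. Put $\pi_{(0)}=\pi$, and let $\pi_{(i+1)}$ be the kernel of the map from $\pi_{(i)}$ to $(H_1(\pi_{(i)};\Z)/\text{torsion})\otimes\F$. Let $G=\pi/\bigcap\pi_{(i)}$, and let $G_i$ be the image of $\pi_{(i)}$. An element of the intersection is infinitely $p$-divisible in each $H_1(\pi_{(i)};\Z)/\text{torsion}$, so it is trivial there. Hence $H_1(G_i;\Q)=H_1(\pi_{(i)};\Q)$, and $G$ is RFRS with chain $(G_i)$. It is infinite, by Step~1 and the assumption on $k$. Write $\D=\D(G)$.

Every derivation $\pi\to\D$ factors through $G$. To see this, kill in $\pi$ a single element of the kernel of $\pi\to G$. This does not change the first Betti numbers of the $\pi_{(i)}$. By L\"uck's theorem it does not change the dimension of $H^1(\pi;\D)$, so every derivation vanishes on that element.

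Attach 2-cells to $X_1$ and to $\Gamma_1$ along the extra loops. By \eqref{eq:cover} and L\"uck's theorem, the second cohomology of the resulting pair with coefficients in $\D$ has dimension at most $b$. So the values of derivations on the crossing loops form a subspace of codimension at most $b$.

Discard at most $b$ further copies of $N$, by filling them with 1-handlebodies. This changes neither $\pi$ nor \eqref{eq:cover}. We can arrange that the crossing loops $a_j$ of the remaining $k'\ge k-2b$ copies admit derivations $D_j\colon G\to\D$ with $D_j(a_i)=\delta_{ij}$.

Extend the $a_j$ to a finite generating set of $G$. Apply Theorem~\ref{thm:kielak} to the matrix of values of the $D_j$ on these generators. We obtain $\varphi\colon G'\to\Z$, where $d=[G:G']$ is a power of $p$.

Give the Cayley graph of $G$ a height function which is equivariant for $\varphi$. Let $\varepsilon$ be the edge from $g$ to $ga_j$. To the edge from $\gamma$ to $\gamma s$, assign the coefficient of $g$ in the Novikov expansion of $\gamma D_j(s)$. These numbers sum to zero around every loop, since $D_j$ is a derivation on $G$. They are therefore the jumps of a function $f_\varepsilon\colon G\to\Q$. The jumps are $G'$-equivariant in $\varepsilon$, and have two further properties.
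\begin{itemize}
\item[(i)] The jump of $f_\varepsilon$ is one across $\varepsilon$, and zero across every other edge labelled by one of the $a_i$.
\item[(ii)] In any bounded range of heights, $f_\varepsilon$ jumps across only finitely many edges.
\end{itemize}

\subsubsection*{Step 3. A long segment}

Let $X'$ be the cover of $X_1$ given by $G'$. Its boundary is assembled from $dk'$ copies of $K_0$, since $\pi_1K_0$ dies in $G$. Represent $\varphi$ by a map $X'\to\mathbb R/\Z$ which sends the blocks to $0$, apart from collars of their ports. Make it transverse to $\frac12$ \cite[Section~9.5]{FQ}, and lift it to a height function on the infinite cyclic cover.

Let $n$ be a large power of $p$. Let $X''$ be the part of this cover with height in $[\frac12,n+\frac12]$. Below, $O(1)$ denotes a quantity bounded independently of $n$.

Fix a constant $C$ larger than the change in height across any torus and along any lift of a disc bounded by $R$. \emph{Keep} the blocks whose height is more than $2C$ from both ends. There are $m=ndk'-O(1)$ of these. Let $\Gamma$ be the graph whose vertices are the kept blocks and whose edges are the tori between them.

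Where a kept block meets one which is not kept, compress the torus along the longitudinal disc in the latter, and attach a 3-handle along the resulting sphere. This erases one component of the unlink which defines the kept block. The boundary is now $M\sqcup Z$, where $M$ is made of the kept blocks. The closed 3-manifold $Z$ lies near the two ends, and up to homeomorphism it is independent of $n$ for large $n$.

Gluing the ends of $X''$ gives a cover of $X_1$ of degree $nd$. By \eqref{eq:cover}, we have $b_2(X'')\le ndb+O(1)$. Also by \eqref{eq:cover}, the extra loops of the kept blocks satisfy at most $ndb$ independent relations in $H_1(X'')$.

\subsubsection*{Step 4. A map to a graph}

Choose a base point in each kept block. Consider the groupoid of paths in $X''$ between these points. Identify two paths when they have lifts to the $G$-cover with the same endpoints. Let $P$ be the group generated by this groupoid, with its compositions as relations. It is a free product of a free group and finitely generated subgroups of $G$. So $P$ is finitely generated and torsion-free.

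Each oriented edge $e$ of $\Gamma$ is a morphism in the groupoid, and each of its lifts is an edge of the Cayley graph. For a morphism $\gamma$, choose a lift and put
\[
D_e(\gamma)=\sum_\sigma\,(\text{jump of }f_{\sigma e}\text{ along }\gamma)\,\sigma\in\Q P.
\]
Here $\sigma$ runs over the morphisms from the start of $\gamma$ to the start of $e$, and $\sigma e$ is the lift of $e$ at the end of the lift of $\sigma$.

The edges $\sigma e$ are distinct translates of one edge under $\ker\varphi$. So the sum is finite, by (ii) and equivariance. We have $D_e(\gamma\gamma')=D_e(\gamma)+\gamma D_e(\gamma')$, so $D_e$ defines a derivation on $P$. By (i), $D_e(e')=\delta_{ee'}$. Lemma~\ref{lem:retract} now gives a retraction of $P$ onto the free group on the edges of $\Gamma$.

Join the components of $\Gamma$ by additional edges to form a connected graph $\Gamma'$, without creating new cycles. Compose the retraction with the map which kills a maximal tree. This gives a map $X''\to\Gamma'$, which extends over the 3-handles. On each component of $M$ it is homotopic to the standard map, which sends each block to its vertex and the collar of each torus across its edge. Homotope it to equal the standard map on $M$.

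\subsubsection*{Step 5. The walls}

Fill in $Z$ using Lemma~\ref{lem:fill}. We obtain a 4-manifold $X$ with boundary $M$, a map $X\to\Gamma'$, and the bound $b_2(X)\le ndb+O(1)$.

All but $O(1)$ of the kept blocks still have six ports. The discs bounded by their copies of $R$ are disjoint and lie in $X$. Since $\Gamma'$ is aspherical, we can make the map constant on each of these discs, without changing it on $M$. Make it transverse to the midpoints of the edges, away from the discs. The components of the preimages of the midpoints form a wall system with $m$ blocks. For each block with six ports, the test words are trivial in its piece.

Classes in $H^1(X'')$ which vanish on $Z$ extend over $X$. So the extra loops satisfy at most $ndb+O(1)$ independent relations in $H_1(X)$. Omitting at most one block for each relation, we obtain a tested set with $\delta\le ndb+O(1)$. Theorem~\ref{thm:walls} gives
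\[
nd(k-2b)\le492\,ndb+O(1).
\]
Letting $n\to\infty$, we find $k\le494b$, a contradiction. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Suppose the genera sum to $g$. Choose $g$ disjoint curves on the surfaces which cut them into planar surfaces. Along each curve, replace $(S^1\times D^3,S^1\times D^1)$ by $(D^2\times S^2,D^2\times S^0)$. The surfaces become disjoint discs in a 4-manifold with $b_2\le2g$. Now apply Theorem~\ref{thm:A}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Take $k>500\,b_2(Q)$, and form the boundary connected sum of $k$ copies of the 1-handlebody and capped grope of Section~\ref{sec:def}. Suppose the boundary circles bounded disjoint discs after connected sum with $Q$. Restoring the standard discs for the copies of $U$ would make $L_k$ slice in $D^4\mathbin{\#}Q$. This contradicts Theorem~\ref{thm:A}.
\end{proof}

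\end{document}
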